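\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oP}{\overline P}
\newcommand{\oU}{\overline U}
\newcommand{\per}{{\rm per}}
\DeclareMathOperator{\Der}{Der}
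\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Compact moduli of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that completions of Calabi--Yau moduli by nilpotent orbits parameterize stable pairs, in every dimension. More precisely, any sufficiently fine projective completion has a finite cover which normalizes a closed subvariety of the KSBA space of pairs $(X,\epsilon R)$, $R\in|mL|$. The proof rests on a Hodge-theoretic version of Alexeev and Engel's recognizability, which needs neither Kulikov models nor a global Torelli theorem. We also show that the determinant divisor on a power of $X$ is always recognizable. It gives a stable pair compactification, free of choices, which lies between a completion by nilpotent orbits and the Baily--Borel compactification.
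\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $U$ be a connected component of the moduli space of complex polarized Calabi--Yau manifolds $(X,L)$, with a level structure on the middle cohomology. We require only that $K_X$ is trivial, so abelian and hyperk\"ahler varieties are included. Hodge theory compactifies $U$ in two ways. There is a Baily--Borel compactification $\oU^{\rm BB}$, on which the Hodge line bundle is ample \cite{BFMT}. There are also the \emph{completions by nilpotent orbits} of Deng and Tsimerman \cite{DT}, which carry out a program of Kato and Usui \cite{KU} and generalize toroidal compactifications \cite{AMRT}. Such a completion is built from a normal crossings compactification $S\supset U$ by subdividing its monodromy cones. Liu and Shen \cite{LS} proved that for every $S$, some subdivision gives a projective completion.

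A boundary point of these spaces is a piece of linear algebra, and one would like it to be a variety. Birational geometry supplies limit varieties once a divisor has been chosen: the pairs $(X,\epsilon R)$ with $R\in|mL|$ have a projective KSBA compactification $\oP$ by semi log canonical (slc) pairs \cite{KX,Bi1}. But $\oP$ is larger than $U$ by $\dim|mL|$. If one removes the extra parameters by an arbitrary choice of $R$, the stable limits are in general not determined by limit Hodge structures.

The two theories are known to match for principally polarized abelian varieties, using the theta divisor \cite{Al}, and for K3 surfaces, using the rational curve divisor \cite{AE}. Both proofs use a locally symmetric period space and an explicit supply of degenerations. Neither is available for a general Calabi--Yau threefold. We show that they are not needed.

\begin{maintheorem}[Thm.~\ref{thm:main}]\label{A}
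Fix $m$ with $\dim|mL|\ge\dim U$. Every normal crossings compactification of $U$ has a toroidal modification $S_0$ with the following property. For any projective completion $T$ by nilpotent orbits built from $S_0$, there is a closed subvariety of $\oP$ whose normalization is a finite cover of $T$.

If this cover has degree $d$, then $T$ itself normalizes the closure of the corresponding family of unordered $d$-tuples $\{(X,\epsilon R_1),\dots,(X,\epsilon R_d)\}$ in $\Sym^d\oP$.
\end{maintheorem}

The multivalued divisor $\{R_i\}$ involves a choice. There is also a single, canonical divisor, if we replace $X$ by a power. Let $s_1,\dots,s_N$ be a basis of $H^0(X,mL)$, and set
$$\Theta:=\{\det(s_i(x_j))=0\}\subset X^N.$$
We call $\Theta$ the \emph{theta divisor} of $(X,mL)$. For a principal polarization and $m=1$, it is the usual one. Let $\oU^\Theta$ be the normal compactification of $U$ defined by the stable limits of the pairs $(X^N,\epsilon\Theta)$.

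\begin{maintheorem}[Thm.~\ref{thm:theta}]\label{B}
For any $m$ with $N>0$, and any sufficiently fine projective completion $T$ by nilpotent orbits, there are morphisms $T\to\oU^\Theta\to\oU^{\rm BB}$.
\end{maintheorem}

Here ``sufficiently fine'' means built from a suitable toroidal modification $S_0$, as in Theorem~\ref{A}. Both theorems hold more generally for families of Calabi--Yau varieties with canonical singularities (Def.~\ref{def:param}). For a Type IV arithmetic quotient, lying between a toroidal and the Baily--Borel compactification is the same as being semitoroidal \cite[Thm.~5.14]{AE}. So Theorem~\ref{B} is the general form of the statement proven for K3 surfaces in \cite{AE}. Together with \cite{LS}, the theorems give:

\begin{maincorollary}
In every dimension, the moduli space $U$ has a projective completion by nilpotent orbits which normalizes a compactification by tuples of stable pairs. For hyperk\"ahler manifolds of any deformation type, the normalized compactification by the pairs $(X^N,\epsilon\Theta)$ is semitoroidal.
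\end{maincorollary}

The proofs go as follows. On any boundary divisor of any birational model of $U$, we single out the rational functions which depend only on the limit period point. They form the \emph{period field} (Def.~\ref{def:per}). We call a rational map from $U$ to a projective variety \emph{recognizable} if its limit along every divisor is defined over the period field. A recognizable map becomes regular after toroidal blow-ups alone, and then descends to completions by nilpotent orbits (Thm.~\ref{thm:extend}).

The geometric input is that every polarized slc limit has its moduli in the period field (Thm.~\ref{thm:torelli}). To see this, we lift a vector field which fixes the limit period to a resolution of the total space, modulo the uniformizer. The lift has poles, but they are contracted to codimension two in the slc central fiber.

What remains is the motion of the limit divisor in its linear system. For Theorem~\ref{A} we remove it by taking all divisors at once: the cycle swept out by $|mL|$ is a recognizable point of the Chow variety of $\oP$ (Prop.~\ref{prop:chow}). Hence the space of pairs becomes equidimensional over $T$, and general hypersurfaces cut it down to a finite cover. For Theorem~\ref{B} there is no motion, because the determinant is the only alternating section, and this persists in the limit.

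Two things are not proven here. We do not know whether one can always take $d=1$ in Theorem~\ref{A}, and we do not describe the required subdivisions explicitly.

\subsection*{Relation to earlier work}
The idea of recognizability, that a limit should not depend on the chosen smoothing, is due to Alexeev and Engel \cite{AE}. So is the plan of resolving the map to the KSBA space by toric blow-ups. Their definition refers to Kulikov surfaces, and ours is modeled on it. Odaka \cite{Od} gave another approach to their theorem; the reduction to smooth points of the boundary in Section~\ref{sec:rec} appears in his account. The full space of pairs was studied for degree $2$ K3 surfaces by Laza \cite{La}. Birkar \cite{Bi2} recently constructed compactifications from divisors defined by jets, and asked how compactifications defined by canonical divisors compare to Hodge-theoretic ones.

Several tools are borrowed. Lifting vector fields with poles along the discrepancy divisor is Ambro's method for klt Calabi--Yau fibrations \cite{Am}; we apply it to a degenerate fiber. Saturating an ideal under logarithmic derivations is a device from resolution of singularities \cite{ATW}. The map to the Chow variety imitates the Chow quotients of \cite{KSZ}, and the slicing argument is as in \cite{KV}. The divisor $\Theta$ is the Slater determinant which underlies Berman's approach to K\"ahler--Einstein metrics \cite{Ber}.

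\subsection*{Summary of contents}
Section~\ref{sec:moduli} sets up the two kinds of compactification. Section~\ref{sec:per} defines the period field. In Section~\ref{sec:degen} we show that it contains the moduli of slc limits, and in Section~\ref{sec:rec} we prove the extension theorem for recognizable maps. Theorem~\ref{A} is proven in Section~\ref{sec:main}, and Theorem~\ref{B} in Section~\ref{sec:theta}.

\section{Moduli of Calabi--Yau varieties}\label{sec:moduli}

\subsection{Parameter spaces}
We work over $\C$. A \emph{Calabi--Yau variety} is a projective variety $X$ of dimension $n\ge1$ with canonical singularities and $\omega_X\simeq\cO_X$. A polarization is an ample line bundle $L$. The group $\Aut(X,L)\subset\Aut(X)$ is finite, and polarized Calabi--Yau varieties with a fixed Hilbert polynomial have a coarse moduli space \cite{Vi}.

\begin{definition}\label{def:param}
A \emph{parameter space} is a smooth, connected, quasiprojective variety $U$ of positive dimension, together with:
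\begin{enumerate}
\item A polarized integral variation of Hodge structure $\bV$ with neat monodromy, whose last nonzero Hodge bundle $\lambda$ has rank one.
\item A rational map $u\mapsto(X_u,L_u)$ to the coarse moduli space, generically finite onto its image.
\end{enumerate}
We require the following compatibility. After a generically finite base change and shrinking, there is a family $(X,L)$ inducing (2), a simultaneous resolution $\widetilde X$, and for some $k\ge 1$ a morphism of rational variations
\begin{equation}\label{eq:star}
\bV^{\otimes k}\to H^n(\widetilde X)\quad\textrm{taking $\lambda^k$ isomorphically onto }H^{n,0}(\widetilde X).
\end{equation}
\end{definition}

Condition \eqref{eq:star} is independent of the resolution. It is inherited by the powers $X^N$.

\begin{example}\label{ex:param}
The moduli space of polarized Calabi--Yau manifolds with a level $\ell\ge3$ structure on $\bV=H^n(X,\Z)/{\rm tors}$ is a union of parameter spaces and points. Indeed, deformations are unobstructed. An automorphism of $(X,L)$ preserving the level acts trivially on $H^n(X,\C)$, hence on $H^1(T_X)$. So the coarse space is smooth and carries $\bV$.

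For hyperk\"ahler manifolds we can instead take a neat arithmetic quotient of the Type IV period domain, with $\bV$ the primitive second cohomology and $k=n/2$.
\end{example}

\subsection{Completions of the period map}
Fix a parameter space $U$, and let $S\supset U$ be a smooth projective compactification with simple normal crossings (snc) boundary $D=\sum D_i$. A \emph{toroidal modification} of $S$ is a sequence of blow-ups of closed boundary strata.

Local monodromies are unipotent by neatness. Let $N_i$ be their logarithms. The Hodge bundles extend to subbundles of the canonical extension $\cV$ of $\bV\otimes\cO_U$ \cite{Sc}, and we keep the notation $\lambda$. Let $x_i$, $i\in I$, be local equations of the components of $D$ containing an open stratum $D_I^\circ$. If $\sigma$ is a local generator of $\lambda$, then in a flat frame the vector
$$\Psi=\exp\Big(-\sum_{i\in I}\frac{\log x_i}{2\pi\sqrt{-1}}N_i\Big)\sigma$$
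is holomorphic and nonzero. The \emph{limit period point} at $s\in D_I^\circ$ is the orbit of the line $[\Psi(s)]$ under $\exp(\sum_{i\in I}\C N_i)$. It is part of the data of the nilpotent orbit.

\begin{definition}
An irreducible curve $C\subsetneq S$, with generic point in $D_I^\circ$, is \emph{stationary} if the limit period point is constant on a nonempty analytic open subset of $C\cap D_I^\circ$.
\end{definition}

\begin{definition}\label{def:sub}
A normal projective variety $T$ is a completion \emph{subordinate to $S$} if there are birational morphisms $S\leftarrow S'\to T$, with $S'$ normal and projective, such that every curve contracted by $S'\to T$ maps to a point or a stationary curve of $S$.
\end{definition}

\begin{example}
Any normal projective model dominating $S$ is subordinate to $S$. If $U$ is an arithmetic quotient and $S$ is toroidal, this includes all projective refinements of its fan.
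\end{example}

\begin{example}\label{ex:DT}
Suppose the period map is generically finite, as in Example~\ref{ex:param}. A completion by nilpotent orbits is obtained as follows \cite[Thm.~2.8]{DT}, \cite[Defs.~1.1, 1.2]{LS}. One subdivides the cones $\sum_{i\in I}\mathbb R_{\ge0}N_i$ of $S$, and takes a compatible smooth projective model $S'\to S$. Each point of $S'$ over $D_I^\circ$ is assigned a cell $\tau$ of the subdivision of the $I$th cone, and the orbit of its limit Hodge flag under $\exp(\C\tau)$. The morphism $S'\to T$ contracts the connected sets on which these data are constant modulo monodromy.

On an open piece of a contracted curve, the $\exp(\C\tau)$-orbit is constant, because the monodromy group is countable. Since $\C\tau\subset\sum_{i\in I}\C N_i$, the image of the curve in $S$ is a point or is stationary. So if $T$ is projective, it is subordinate to $S$. For any $S$, a projective $T$ exists \cite[Thm.~0.1]{LS}.
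\end{example}

\subsection{Stable pairs}\label{sec:pairs}
A \emph{stable pair} $(Y,\epsilon R)$ consists of a connected projective variety $Y$ with $K_Y\sim_\Q0$, and an effective, ample, $\Q$-Cartier, integral divisor $R$, such that $(Y,\epsilon R)$ is slc for $0<\epsilon\ll1$. We use the following theorem \cite{KX,Bi1}; see \cite{Ko} for families of pairs. The closure of an irreducible family of stable pairs is a proper Deligne--Mumford stack with a projective coarse space. In particular, stable limits over a discrete valuation ring exist after a finite extension and are unique. We fix $r>0$ such that $rR$ is Cartier and very ample for all pairs in the closure.

\begin{lemma}\label{lem:model}
Let $\cO$ be a discrete valuation ring essentially of finite type over $\C$, with residue field $\kappa$. Let $(\cX,\epsilon\cR)\to\Spec\cO$ be a family of stable pairs, whose generic fiber is a Calabi--Yau variety and whose central fiber is $(X_0,\epsilon R_0)$. Then:
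\begin{enumerate}
\item $(\cX,X_0)$ is log canonical, $\cX$ is canonical, and $\omega_{\cX/\cO}\simeq\cO_\cX$.
\item $H^0(\cX,\cO_\cX(\cR))\otimes\kappa=H^0(X_0,\cO_{X_0}(R_0))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(\cX,X_0)$ is log canonical by local stability. As $X_0$ is Cartier and the generic fiber is canonical, $\cX$ is canonical. The divisor of a volume form of the generic fiber is vertical and $\Q$-linearly trivial, so it is a multiple of $X_0$. The multiple is an integer since $X_0$ is reduced. This proves (1).

The sheaf $\cO_\cX(\cR)$ is Cohen--Macaulay \cite[Cor.~5.25]{KM}. It is invertible at every codimension one point of $X_0$, because such a point is either a regular point of $\cX$, or a node of $X_0$ not lying on $\cR$. So it restricts to $\cO_{X_0}(R_0)$. Its $H^1$ is zero by Kawamata--Viehweg vanishing, which gives (2).
\end{proof}

\begin{lemma}\label{lem:roots}
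Fix an slc projective variety $Y$ and a line bundle $M$. The divisors $R$ for which $(Y,\epsilon R)$ is a stable pair and $rR\in|M|$ lie in finitely many linear equivalence classes.
\end{lemma}

\begin{proof}
Let $Y^\circ$ be the open set where $Y$ is smooth or analytically isomorphic to $\{xy=0\}$. Its complement has codimension at least two. At a double point, let $g_1,g_2$ be equations of $R$ on the two branches. Since $rR$ is Cartier, $(g_1/g_2)^r$ is a unit on the double locus, and so is $g_1/g_2$. Thus $R$ is Cartier on $Y^\circ$, and defines an $r$th root of $M|_{Y^\circ}$. The group $\Pic(Y^\circ)[r]$ is finite, being a quotient of $H^1(Y^\circ,\mu_r)$.
\end{proof}

\section{The period field}\label{sec:per}

Let $K$ be a finitely generated extension of $\C(U)$, and let $v$ be a divisorial valuation of $K/\C$. That is, its valuation ring $\cO$ is the local ring of a prime divisor on a smooth model of $K$. Let $t$ be a uniformizer and $\kappa$ the residue field. Write $\cV_\cO$ for the canonical extension of the pullback of $\bV$, and $\sigma\in\cV_\cO$ for a generator of $\lambda$. As local monodromies are unipotent, canonical extensions commute with pullback.

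A $\C$-derivation $\partial$ of $\cO$ is \emph{logarithmic} if $\partial t\in t\cO$. It then induces a derivation $\bar\partial$ of $\kappa$, and $\nabla_\partial$ preserves $\cV_\cO$. There is an exact sequence
\begin{equation}\label{eq:der}
0\to\kappa\cdot t\partial_t\to\Der_{\log}(\cO)\otimes\kappa\to\Der(\kappa)\to0.
\end{equation}

\begin{definition}\label{def:per}
A logarithmic derivation $\partial$ is \emph{stationary} if
$$\nabla_\partial\sigma\in\cO\sigma+t\cV_\cO.$$
A derivation of $\kappa$ is \emph{stationary} if it equals $\bar\partial$ for a stationary $\partial$. The \emph{period field} $\kappa^\per\subset\kappa$ is the common kernel of the stationary derivations.
\end{definition}

Modulo $t$, the operator $\nabla_{t\partial_t}$ is a multiple of the logarithm of monodromy. So the stationary derivations of $\kappa$ are the vector fields on the divisor along which the limit period point does not move. Like any kernel of derivations, $\kappa^\per$ is algebraically closed in $\kappa$.

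\begin{lemma}\label{lem:ext}
Let $K'/K$ be a finitely generated extension, and let $v'$ be a divisorial valuation of $K'$ with $v'|_K=ev$, $e>0$. Then $(\kappa')^\per$ is algebraic over $\kappa^\per$.
\end{lemma}

\begin{proof}
We claim that a derivation $\xi'$ of $\kappa'$ is stationary whenever it extends a stationary derivation $\bar\partial$ of $\kappa$. Lift $\xi'$ to a logarithmic derivation $\partial'$ of $\cO'$. By \eqref{eq:der}, its image in $\Der_{\log}(\cO)\otimes\kappa'$ differs from $\partial$ by a multiple of $t\partial_t$. The image of $t'\partial_{t'}$ is $e\,t\partial_t$. So we can change $\partial'$ by a multiple of $t'\partial_{t'}$ to make its image equal to $\partial$. Then $\partial'$ is stationary.

Let $a\in(\kappa')^\per$. By the claim, applied to $\partial=0$, all $\kappa$-derivations of $\kappa'$ kill $a$. So $a$ is algebraic over $\kappa$. Any stationary derivation of $\kappa$ extends to $\kappa'$, and the extension kills $a$. It therefore kills the coefficients of the minimal polynomial of $a$.
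\end{proof}

\section{Degenerations along a divisor}\label{sec:degen}

\subsection{The field of moduli}\label{sec:mod}
Let $Y$ be a projective scheme over a finitely generated field $\kappa/\C$, and $M$ a very ample line bundle. A basis of $H^0(Y,M)$ gives a $\kappa$-point $[Y]$ of a Hilbert scheme, on which the general linear group acts. Let $\Sigma$ be the smallest invariant closed subvariety containing this point. Invariant rational functions on $\Sigma$ are defined at $[Y]$.

\begin{definition}
The \emph{field of moduli} $\Mod(Y,M)\subset\kappa$ consists of the values at $[Y]$ of the invariant rational functions on $\Sigma$.
\end{definition}

Spread $(Y,M)$ out over a variety $B$ with function field $\kappa$. By Rosenlicht's theorem \cite{Ro}, a dense invariant open subset of $\Sigma$ has a geometric quotient. So after shrinking $B$, there is a dominant morphism
$$q\colon B\to Q,\qquad\C(Q)=\Mod(Y,M),$$
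whose fibers are the isomorphism classes of the polarized schemes $(Y_b,M_b)$.

\subsection{Lifting stationary derivations}
We keep the notation of Section~\ref{sec:per}. Let $(\cX,\epsilon\cR)\to\Spec\cO$ be a family of stable pairs. Assume that the generic fiber $X$ is a Calabi--Yau variety, and that a morphism \eqref{eq:star} is defined over $K$. Set $M=\cO_\cX(r\cR)$ and $M_0=M|_{X_0}$, and let $\Omega$ be a generator of $\omega_{\cX/\cO}$.

\begin{theorem}\label{thm:torelli}
The morphism \eqref{eq:star} takes $\sigma^k$ to a unit multiple of $\Omega$, and
$$\Mod(X_0,M_0)\subset\kappa^\per.$$
\end{theorem}

\begin{proof}
\emph{Step 1: A resolution.} At a codimension one point of $X_0$, either $X_0$ and $\cX$ are regular, or $X_0$ has a node and $\cX$ is \'etale locally $xy=t^a$. Blowing up the double locus repeatedly, we make the total space regular and the fiber snc over the latter points. The divisors extracted over these points have log discrepancy $0$ for $(\cX,X_0)$. Now resolve without changing the snc locus. We obtain a projective resolution $\pi\colon\cY\to\cX$ whose central fiber $Y_0=\{t=0\}$ has snc support.

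Let $\Omega^p$ denote the sheaf of relative logarithmic $p$-forms of $\cY/\cO$, and let $\cT$ be the dual of $\Omega^1$. Let $E$ be the divisor of $\Omega$, as a rational section of $\Omega^n$. A vertical divisor appears in $E$ with its log discrepancy for $(\cX,X_0)$, and a horizontal one with its discrepancy for $X$. So $E\ge0$ by Lemma~\ref{lem:model}. By construction,
\begin{equation}\label{eq:codim}
\pi(E)\cap X_0\textrm{ has codimension at least two in }X_0.
\end{equation}
Multiplication and contraction with $\Omega$ give isomorphisms $\cO_\cY(E)\simeq\Omega^n$ and $\cT(E)\simeq\Omega^{n-1}$.

\smallskip
\emph{Step 2: Hodge bundles.} We use Steenbrink's theorem \cite{St1}, \cite[Thm.~2.11]{St2}; see \cite[Sec.~7]{IKN} for a base of any dimension. The $\cO$-modules $H^q(\cY,\Omega^p)$ are free. They are the Hodge graded pieces of $\mathbb H^{p+q}(\cY,\Omega^\bullet)$, which is the Deligne extension with residue eigenvalues in $[0,1)$.

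Polarizable variations form a semisimple category. So a morphism between them is a projection onto a direct summand followed by the inclusion of a direct summand. The same is then true for the induced maps of Deligne extensions, and of their graded pieces. This has two consequences.

First, \eqref{eq:star} takes $\sigma^k$ to a generator of $H^0(\cY,\Omega^n)$. The form $\Omega$ is also a generator, as $E$ does not contain $Y_0$. This proves the first assertion.

Second, cup product gives an isomorphism
\begin{equation}\label{eq:lef}
c_1(\pi^*M)\colon H^0(\cY,\Omega^{n-1})\xrightarrow{\ \sim\ }H^1(\cY,\Omega^n).
\end{equation}
It suffices to check this on a general fiber, where both sides have the same dimension. There $c_1(\pi^*M)$ is represented by a semipositive form $\omega$, positive on a dense open set. So $\int\alpha\wedge\bar\alpha\wedge\omega\neq0$ for every nonzero holomorphic $(n-1)$-form $\alpha$, and the map is injective.

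\smallskip
\emph{Step 3: The obstruction class.} Let $\partial$ be a stationary derivation of $\cO$. By a \emph{lift} of $\partial$ we mean a logarithmic derivation $\tilde\partial$ of $\cO_\cY$ extending $\partial$, together with an operator $\delta$ on $\pi^*M$ satisfying $\delta(fs)=f\delta(s)+\tilde\partial(f)s$. Lifts exist locally, since $\cY/\cO$ is log smooth. They form a torsor under the relative Atiyah algebra $\cA$, an extension of $\cT$ by $\cO_\cY$. Let $o\in H^1(\cA(E))$ be the image of the class of this torsor.

Twisting by $E$ gives an exact sequence $0\to\Omega^n\to\cA(E)\to\Omega^{n-1}\to0$. Its connecting maps are, up to a constant, cup product with $c_1(\pi^*M)$. By \eqref{eq:lef}, we get an exact sequence
$$0\to H^1(\cA(E))\to H^1(\Omega^{n-1})\to H^2(\Omega^n).$$
The image of $o$ in the middle term is the contraction of $\Omega$ with the Kodaira--Spencer class of $\partial$. By Griffiths' formula, it is the class of $\nabla_\partial\Omega$ in $F^{n-1}/F^n$, up to sign. Since $\partial$ is stationary and $\sigma^k$ maps to a unit multiple of $\Omega$, this class is divisible by $t$. As $H^2(\Omega^n)$ is torsion-free, we conclude that
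$$o\in t\,H^1(\cA(E)).$$

\smallskip
\emph{Step 4: Descent to $X_0$.} It follows that $o$ vanishes in $H^1(\cA(E)/t)$. So over $\cX\setminus\pi(E)$, we can choose local lifts of $\partial$ which agree modulo $t$. They preserve multiples of $t$. Hence they define a derivation of $\cO_{Y_0}$ extending $\xi=\bar\partial$, and a compatible operator on $\pi^*M|_{Y_0}$, over this open set.

The singularities of $\cX$ are rational, so $\pi_*\cO_{Y_0}=\cO_{X_0}$. Thus the derivation and the operator descend to $X_0\setminus\pi(E)$. They extend to all of $X_0$, by \eqref{eq:codim} and the $S_2$ property.

In a basis of $V=H^0(X_0,M_0)$, the operator has the form $\xi+A$, for a matrix $A$ over $\kappa$. It extends to compatible derivations of $\Sym V$ and of $\bigoplus_jH^0(X_0,M_0^j)$. So it preserves the homogeneous ideal of $X_0$. This says that the derivative of the Hilbert point $[X_0]$ along $\xi$ is the infinitesimal action of $-A$. Therefore $\xi$ kills the values of all invariant functions.
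\end{proof}

\section{Recognizable maps}\label{sec:rec}

Let $K=\C(U)$. A rational map $g$ from $U$ to a projective variety $Y$ is a $K$-point of $Y$. For a divisorial valuation $v$ of $K$ with residue field $\kappa$, let $g_v\in Y(\kappa)$ be its specialization.

\begin{definition}
The map $g$ is \emph{recognizable} if $g_v\in Y(\kappa^\per)$ for every divisorial valuation $v$.
\end{definition}

\begin{lemma}\label{lem:smooth}
For any snc compactification $(S,D)$ of $U$, a recognizable map is regular on $S\setminus{\rm Sing}\,D$.
\end{lemma}

\begin{proof}
Suppose not. Since $S$ is smooth, the exceptional locus of the normalized graph of $g$ over $S$ is a divisor. So it has a component whose generic point maps to a point $z\in S\setminus{\rm Sing}\,D$ of codimension at least two. Let $v$ be the corresponding valuation. The normalized graph is finite over $S\times Y$. So $\kappa$ is algebraic over the field generated by $\kappa(z)$ and the coordinates of $g_v$.

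Choose a nonzero $\kappa(z)$-derivation $\xi$ of $\kappa$, and lift it to a logarithmic derivation $\partial$ of $\cO$. Restricting to $\cO_{S,z}$, it defines an element of $T_S(-\log D)\otimes\kappa$ whose image in $T_S\otimes\kappa$ is zero. If $z\notin D$, this element is zero. Otherwise it is a multiple of $x\partial_x$, where $x$ is a local equation of $D$. In that case $t\partial_t$ defines $v(x)\,x\partial_x\neq0$, so we can change the lift to make the element zero.

Taking $\sigma$ to be a local generator of $\lambda$ on $S$, we now have $\nabla_\partial\sigma\in t\cV_\cO$. So $\xi$ is stationary, and kills the coordinates of $g_v$ as well as $\kappa(z)$. Hence $\xi=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:extend}
Let $g\colon U\dashrightarrow Y$ be recognizable, and let $S$ be an snc compactification of $U$. There is a toroidal modification $S_0\to S$ such that:
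\begin{enumerate}
\item $g$ is regular on $S_0$.
\item $g$ contracts the stationary curves of $S_0$.
\item $g$ is regular on every completion subordinate to $S_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\mathfrak a\subset\cO_S$ be the base ideal of a linear system without fixed part defining $g$. Let $\mathfrak m$ be its \emph{saturation}: the smallest ideal containing $\mathfrak a$ which is stable under $T_S(-\log D)$. In local coordinates $x_i,y_j$ with $D=\{\prod x_i=0\}$, the ideal $\mathfrak m$ is stable under $x_i\partial_{x_i}$ and $\partial_{y_j}$. So it is generated by monomials in the $x_i$, cf.~\cite{ATW}. By \cite{Go}, there is a toroidal modification $\rho\colon S_0\to S$ for which $\mathfrak m\cO_{S_0}=\cO_{S_0}(-F)$, with $F$ a boundary divisor.

Write $\mathfrak a\cO_{S_0}=\mathfrak a_0(-F)$. The logarithmic tangent bundle of $S_0$ is $\rho^*T_S(-\log D)$, so saturation commutes with pullback. It also commutes with twisting by a boundary divisor. Hence the saturation of $\mathfrak a_0$ is the unit ideal, and the same holds for its pullback to any further toroidal modification. The ideal of a boundary divisor is stable under logarithmic derivations. So none of these pullbacks vanishes along a boundary divisor. Nor do they vanish along any other divisor, since they agree with $\mathfrak a$ on $U$. Thus, on each of these models, the pullback of $\mathfrak a_0$ cuts out the indeterminacy locus of $g$.

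Suppose $\mathfrak a_0$ vanishes at a point $s$. By Lemma~\ref{lem:smooth}, the open stratum containing $s$ has codimension $c\ge2$. Blow up its closure. Then $g$ is undefined along the entire fiber $\bP^{c-1}$ over $s$. But a general point of this fiber is a smooth point of the new boundary, contradicting Lemma~\ref{lem:smooth}.

(2) Let $C$ be a stationary curve. At a general point, choose coordinates $x_i,y_j,z$ such that the boundary is $\{\prod x_i=0\}$ and $C=\{x_i=y_j=0\}$. Along $C$, the vector $\partial_z\Psi$ lies in the span of $\Psi$ and the $N_i\Psi$. In other words, $\nabla_{\partial_z}\sigma$ lies in the span of $\sigma$ and the $\nabla_{x_i\partial_{x_i}}\sigma$ in $\cV|_C$. This is an algebraic condition, so it holds at the generic point of $C$. Thus there is a vector field
$$\textstyle\partial=\partial_z+\sum a_ix_i\partial_{x_i},\qquad a_i\in\cO_{S_0,C},$$
with $\nabla_\partial\sigma$ proportional to $\sigma$ along $C$.

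Let $v$ be the order of vanishing along $C$. Since $\partial$ preserves the ideal of $C$, it is logarithmic for $v$, and it is stationary by construction. So $\bar\partial$ kills the coordinates of $g_v$. By (1) these lie in $\C(C)$, where $\bar\partial$ acts as $\partial_z$. Hence $g|_C$ is constant.

(3) Take $S_0\leftarrow S'\to T$ as in Definition~\ref{def:sub}. By (1) and (2), the morphism $S'\to Y$ contracts every curve contracted by $S'\to T$. The fibers of $S'\to T$ are connected and $T$ is normal, so $S'\to Y$ factors through $T$.
\end{proof}

\section{Main theorem for completions by nilpotent orbits}\label{sec:main}

\subsection{The cycle of a linear system}
Fix $m$ and let $h=\dim|mL|\ge0$. Let $\oP$ be the closure of the set of pairs $(X_u,\epsilon R)$, for general $u\in U$ and all $R\in|mL_u|$, in the coarse moduli space of stable pairs.

\begin{lemma}\label{lem:dim}
For any polarized variety $(Y,M)$, the points $(X_0,\epsilon R_0)\in\oP$ with $(X_0,\cO(rR_0))\simeq(Y,M)$ form a set of dimension at most $h$.
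\end{lemma}

\begin{proof}
Every point of $\oP$ is the limit of a one-parameter family of pairs $(X_u,\epsilon R)$. So $\dim|R_0|=h$ by Lemma~\ref{lem:model}(2). By Lemma~\ref{lem:roots}, only finitely many linear systems $|R_0|$ on $Y$ occur.
\end{proof}

Because $\Aut(X_u,mL_u)$ is finite, the image $W_u\subset\oP$ of $|mL_u|$ is an irreducible subvariety of dimension $h$. We obtain a rational map to the Chow variety
$$c\colon U\dashrightarrow\Chow_h(\oP),\qquad u\mapsto[W_u].$$

\begin{proposition}\label{prop:chow}
The map $c$ is recognizable.
\end{proposition}

\begin{proof}
Let $W_K\subset\oP_K$ be the generic member of the family $W_u$. Fix a divisorial valuation $v$ of $K$, and let $W_\cO\subset\oP_\cO$ be the closure of $W_K$. Then $c_v$ is the Chow point of the central fiber of $W_\cO$. It suffices to show that each component $W_0$ of this fiber is defined over an algebraic extension of $\kappa^\per$. Indeed, $c_v$ is then algebraic over $\kappa^\per$, which is algebraically closed in $\kappa$.

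The generic point of $W_0$ has codimension one in $W_\cO$. So it is the center of a divisorial valuation of the function field $K(W_K)$, restricting to a multiple of $v$. Extend it to a valuation $v'$ of a finite extension $K'$ of $K(W_K)$, with residue field $\kappa'$. For $K'$ large enough, the generic point of $W_K$ is represented by a pair $(X,\epsilon R)$ over $K'$, the morphism \eqref{eq:star} is defined, and the pair has a stable limit $(X_0,\epsilon R_0)$ over $\kappa'$. This limit is classified by the image $p\in\oP$ of the generic point of $W_0$.

Let $k_0=\Mod(X_0,\cO(rR_0))$. By Theorem~\ref{thm:torelli} and Lemma~\ref{lem:ext}, every element of $k_0$ is algebraic over $\kappa^\per$. Spread the limit pair out over a variety $B$, and take $q\colon B\to Q$ as in Section~\ref{sec:mod}. By Lemma~\ref{lem:dim}, each fiber of $q$ has image of dimension at most $h$ in $\oP$. Hence $\trdeg\,k_0\kappa(p)/k_0\le h$, and therefore
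$$\trdeg\,\kappa^\per\kappa(p)/\kappa^\per\le h.$$
So the image of $W_0$ in $\oP_{\kappa^\per}$ has closure $V$ of dimension at most $h$. As $W_0$ has dimension $h$, it is an irreducible component of $V_\kappa$. The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
By Example~\ref{ex:DT}, it is a special case of:

\begin{theorem}\label{thm:main}
Let $U$ be a parameter space with $\dim U\le h=\dim|mL|$, and let $S$ be an snc compactification. There is a toroidal modification $S_0\to S$ with the following property. For every completion $T$ subordinate to $S_0$, there are a normal projective variety $Z$ and morphisms
$$T\xleftarrow{\ a\ }Z\xrightarrow{\ b\ }\oP$$
such that:
\begin{enumerate}
\item For general $z\in Z$, we have $b(z)=(X_{a(z)},\epsilon R)$ with $R\in|mL_{a(z)}|$.
\item $a$ is finite and surjective, and $b$ is the normalization of its image.
\item With $d=\deg a$, the map $T\to\Sym^d\oP$ sending $u\mapsto b(a^{-1}(u))$ is a morphism, and is the normalization of its image.
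\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:extend} to $c$, using Proposition~\ref{prop:chow}. This gives $S_0$, and $c$ is regular on $T$. Let $W\subset T\times\oP$ be the closure of $W_K$. It is irreducible of dimension $\dim U+h$. Its fiber over any $u\in T$ lies in the support of the cycle $c(u)$. So all fibers of $W\to T$ have dimension $h$. The fibers of $W\to\oP$ have dimension at most $\dim T\le h$. The latter map is generically finite, since $(X,R)$ determines $(X,L)$, and hence $u$, up to finitely many choices.

Embed $W$ in a projective space and fix $e>\dim W$. Vanishing on an irreducible variety of positive dimension imposes at least $e+1$ conditions on forms of degree $e$. The fibers of either projection move in a family of dimension at most $\dim W$. So a general hypersurface of degree $e$ contains no positive-dimensional component of any fiber. Repeating this $h$ times, a general complete intersection
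$$Z'=W\cap H_1\cap\dots\cap H_h$$
is finite over both $T$ and $\oP$. It surjects onto $T$, and it is irreducible by Bertini's theorem.

Consider the open subset of $\oP$ over which $W$ is finite. Pairs of distinct points of $W$ with the same image in this subset form a variety of dimension at most $\dim U+h$. It takes $2h$ conditions for both points to lie on all the $H_i$. So the pairs lying on $Z'$ form a set of dimension at most $\dim U-h<\dim Z'$. Thus $Z'\to\oP$ is generically injective. The normalization $Z$ of $Z'$ satisfies (1) and (2).

Since $T$ is normal and $a$ is finite, taking fibers with multiplicity defines a morphism $T\to\Sym^dZ$. It is injective. Its composition with $\Sym^db$ is finite, and is generically injective because $b$ is. This proves (3).
\end{proof}

\section{The theta divisor}\label{sec:theta}

\subsection{Definition of $\Theta$}
Fix $m$ with $N=h^0(X,mL)>0$, and let $G$ be the symmetric group on $N$ letters.

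\begin{definition}
The \emph{theta divisor} $\Theta\subset X^N$ is the divisor of the section $\det(s_i(x_j))$ of $(mL)^{\boxtimes N}$, where $s_1,\dots,s_N$ is any basis of $H^0(X,mL)$.
\end{definition}

It is ample and $G$-invariant, and $(X^N,\epsilon\Theta)$ is a stable pair. Let $G$ act on $H^0(\cO(\Theta))$ through its action on rational functions. Multiplication by the determinant identifies the invariants with the alternating tensors in $H^0(X,mL)^{\otimes N}$. Therefore
\begin{equation}\label{eq:rigid}
\dim H^0(X^N,\cO(\Theta))^G=1.
\end{equation}

Let $\oP^\Theta$ be the closure of the set of pairs $(X_u^N,\epsilon\Theta_u)$ in the coarse moduli space, and let $\gamma\colon U\dashrightarrow\oP^\Theta$ be the classifying map. It is generically finite. Indeed, the pair has finitely many automorphisms, hence finitely many $G$-actions. The fixed locus of the permutation action is the diagonal $X$, on which $\cO(\Theta)$ restricts to $mNL$.

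\begin{definition}
Let $\oU^\Theta$ be the normalization of $\oP^\Theta$ in the function field $\C(U)$.
\end{definition}

For the moduli space of Calabi--Yau manifolds in Example~\ref{ex:param}, the map $\gamma$ is regular and quasifinite on $U$, by the same argument. So $U$ is open in $\oU^\Theta$.

\subsection{Proof of Theorem~\ref{B}}

\begin{proposition}\label{prop:theta}
The map $\gamma$ is recognizable.
\end{proposition}

\begin{proof}
Fix a divisorial valuation $v$. By Lemma~\ref{lem:ext}, we may pass to a finite extension of $K$. So assume that \eqref{eq:star} is defined, and that $(X^N,\epsilon\Theta)$ has a stable model over $\cO$, with central fiber $(Y,\epsilon\Theta_0)$. By uniqueness of stable models, $G$ acts on it. By \eqref{eq:rigid} and Lemma~\ref{lem:model}(2), the space $H^0(Y,\cO(\Theta_0))^G$ is one-dimensional.

Spread the central fiber and its $G$-action out over a variety $B$, so that this remains true for all $b\in B$. Let $q\colon B\to Q$ be the morphism associated to $(Y,\cO(r\Theta_0))$. By Theorem~\ref{thm:torelli}, applied to $X^N$, we have $\C(Q)\subset\kappa^\per$. So it suffices to show that a fiber of $q$ contains only finitely many isomorphism classes of pairs. Then $\gamma_v$ is algebraic over $\C(Q)$.

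Along a fiber of $q$, identify all the polarized varieties with a fixed one $(Y',M')$. The $G$-actions become homomorphisms to the linear algebraic group $\Aut(Y',M')$. As $G$ is finite, there are finitely many such homomorphisms up to conjugacy, so we may fix the action. By Lemma~\ref{lem:roots}, we may also fix the linear equivalence class of the divisor. Let $\Theta'$ be one of our divisors in this class.

Any other, $\Theta''$, is invariant. So it is cut out by an eigenvector of $G$ in $H^0(\cO(\Theta'))$, with some character $\chi$. The $\chi$-eigenspace is isomorphic to $H^0(\cO(\Theta''))^G$, which has dimension one. Hence $\chi$ determines $\Theta''$, and there are finitely many characters.
\end{proof}

By a \emph{Baily--Borel compactification} $\oU^{\rm BB}$ we mean a normal projective model of $U$ to which every snc compactification maps, in such a way that an ample line bundle pulls back to a power of $\lambda$. It exists for moduli of Calabi--Yau manifolds by \cite[Cor.~1.8]{BFMT}, after normalizing in the level cover. For arithmetic quotients it is the classical one \cite{Mu}.

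\begin{theorem}\label{thm:theta}
Let $U$ be a parameter space and $S$ an snc compactification. There is a toroidal modification $S_0\to S$ such that every completion subordinate to $S_0$ admits a birational morphism to $\oU^\Theta$. If $U$ has a Baily--Borel compactification, there is also a birational morphism $\oU^\Theta\to\oU^{\rm BB}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:theta} and Theorem~\ref{thm:extend}, the map $\gamma$ is regular on a suitable $S_0$, and on all completions subordinate to it. These are normal, so $\gamma$ lifts to $\oU^\Theta$.

For the second statement, it suffices to show that $\lambda$ has degree zero on each curve contracted by $S_0\to\oP^\Theta$. Choose a finite normal cover $S_1\to S_0$ which carries a family of stable pairs inducing $\gamma$, and over whose function field \eqref{eq:star} is defined. For sufficiently divisible $j$, the relative sheaf $\omega^{[j]}$ of the family is the pullback of a line bundle $\Lambda$ on $S_1$.

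The morphism \eqref{eq:star} for $X^N$ identifies $\lambda^{jkN}$ with $\Lambda$ at the generic point. By the first assertion of Theorem~\ref{thm:torelli}, this identification is an isomorphism at every codimension one point, hence everywhere. Over a contracted curve, the family becomes trivial after a finite base change. So $\Lambda$ has degree zero on it.
\end{proof}

\subsection{Hyperk\"ahler manifolds}
By the Torelli theorem \cite{Ma}, a component of the coarse moduli space of polarized irreducible hyperk\"ahler manifolds is an open subset of a Type IV arithmetic quotient $F=\bD/\Gamma$.

\begin{corollary}
The normalization of $\oP^\Theta$ is a semitoroidal compactification of $F$.
\end{corollary}

\begin{proof}
An isomorphism $X^N\simeq(X')^N$ permutes the factors \cite{Bea}, and $\cO(\Theta)$ restricts to $mL$ on each factor. Since $\Pic X$ is torsion-free, the pair $(X^N,\Theta)$ determines $(X,L)$. So $F\dashrightarrow\oP^\Theta$ is birational.

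Apply Theorem~\ref{thm:theta} to $U=\bD/\Gamma'$, for a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, and to a smooth projective toroidal compactification $S$ with snc boundary. Then $S_0$ is again toroidal. Take the common refinement of the finitely many $\Gamma$-translates of its fan, and divide by $\Gamma/\Gamma'$. We find that the normalization of $\oP^\Theta$ is dominated by a toroidal compactification of $F$, and dominates the Baily--Borel compactification. By \cite[Thm.~5.14]{AE}, any normal compactification with these two properties is semitoroidal.
\end{proof}

\begin{thebibliography}{BFMT}

\bibitem[ATW]{ATW} D.~Abramovich, M.~Temkin, J.~W{\l}odarczyk, \emph{Principalization of ideals on toroidal orbifolds}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Al]{Al} V.~Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002).

\bibitem[AE]{AE} V.~Alexeev, P.~Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. 198 (2023).

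\bibitem[Am]{Am} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem[AMRT]{AMRT} A.~Ash, D.~Mumford, M.~Rapoport, Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bea]{Bea} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[Ber]{Ber} R.~Berman, \emph{K\"ahler--Einstein metrics, canonical random point processes and birational geometry}, Proc. Sympos. Pure Math. 97.1 (2018).

\bibitem[Bi1]{Bi1} C.~Birkar, \emph{Moduli of algebraic varieties}, arXiv:2211.11237.

\bibitem[Bi2]{Bi2} C.~Birkar, \emph{Functorial divisor rules and moduli of polarised varieties}, arXiv:2612.25799.

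\bibitem[DT]{DT} H.~Deng, J.~Tsimerman, \emph{On the generalized toroidal completion of period mappings}, arXiv:2506.10109.

\bibitem[Go]{Go} R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[IKN]{IKN} L.~Illusie, K.~Kato, C.~Nakayama, \emph{Quasi-unipotent logarithmic Riemann--Hilbert correspondences}, J. Math. Sci. Univ. Tokyo 12 (2005).

\bibitem[KSZ]{KSZ} M.~Kapranov, B.~Sturmfels, A.~Zelevinsky, \emph{Quotients of toric varieties}, Math. Ann. 290 (1991).

\bibitem[KU]{KU} K.~Kato, S.~Usui, \emph{Classifying spaces of degenerating polarized Hodge structures}, Ann. of Math. Studies 169, 2009.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

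\bibitem[KX]{KX} J.~Koll\'ar, C.~Xu, \emph{Moduli of polarized Calabi--Yau pairs}, Acta Math. Sin. (Engl. Ser.) 36 (2020), arXiv:1906.05907.

\bibitem[KV]{KV} A.~Kresch, A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem[La]{La} R.~Laza, \emph{The KSBA compactification for the moduli space of degree two K3 pairs}, J. Eur. Math. Soc. 18 (2016).

\bibitem[LS]{LS} K.~Liu, Y.~Shen, \emph{Projective completions of period maps by nilpotent orbits}, arXiv:2612.20476.

\bibitem[Ma]{Ma} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Complex and differential geometry, Springer, 2011.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem[Od]{Od} Y.~Odaka, \emph{Semi-toric and toroidal compactifications as log minimal models, and applications to weak K-moduli}, arXiv:2203.09120.

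\bibitem[Ro]{Ro} M.~Rosenlicht, \emph{A remark on quotient spaces}, An. Acad. Brasil. Ci. 35 (1963).

\bibitem[Sc]{Sc} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[St1]{St1} J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[St2]{St2} J.~Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[Vi]{Vi} E.~Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.

\end{thebibliography}

\end{document}
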